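\documentclass[12pt,article]{memoir}
\usepackage{amsthm,amssymb,upgreek,enumitem}
\usepackage[leqno]{mathtools}
\usepackage{esint}
\usepackage{hyperref}
\numberwithin{equation}{chapter}
\setsecheadstyle{\large\bfseries\raggedright}
\setlist[enumerate]{label=(\roman*), wide, labelindent=0pt}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\I}{\mathsf{I}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\sfL}{\mathsf{L}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\y}{\mathsf{y}}
\newcommand{\TF}{\mathsf{TF}}
\newcommand{\cA}{\mathcal{A}}
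\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\uin}{\hat u^{\mathsf{in}}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Generalized Ionization Conjecture\\ with Semiclassical Remainder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For non-relativistic atoms and molecules with total nuclear charge $Z$ and $N\asymp Z$ electrons, $N\le Z+O(1)$, we prove that the ionization energy equals the Thomas-Fermi chemical potential, which is of order $(Z-N)_+^{4/3}$, up to $O((Z-N)_++1)$. We also prove that at distance $\ell$ from the nuclei, all the way to the edge of the system, the ground state density differs pointwise from the Thomas-Fermi density by $O(\ell^{-5}(1+|\log \ell|)^3)$. Both estimates are uniform in the charges and positions of the nuclei.
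\end{abstract}

\chapter{Introduction}
\label{sect-1}

The strong Scott theorem \cite{ILS} and its quantitative version \cite{Iv3} describe the ground state density near a nucleus, and \cite{Iv4} continues this description to larger distances. These papers extract the density from the asymptotics of the total energy. The remainder used in \cite{Iv3,Iv4} is almost $Z^{5/3}$, which is the energy of all the electrons lying farther than $Z^{-5/21}$ from the nuclei. Yet these outer electrons determine the size of the system and its ionization energy. Their behaviour in the leading order is the subject of the generalized ionization conjecture \cite{So2}, proved for atoms only recently \cite{O2,O3}, without remainder estimates.

Our goal is to show that the outer electrons obey Thomas-Fermi theory with the accuracy of one-particle semiclassics, however large $Z$ is. The relative error is the local semiclassical parameter, multiplied in the pointwise estimates by a power of its logarithm.

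We consider the operator
\begin{equation}
\mathsf H_N=\sum_{1\le j\le N}\bigl(-\Delta_{x_j}-V(x_j)\bigr)+\sum_{j<k}\frac1{|x_j-x_k|},\qquad
V(x)=\sum_{1\le m\le M}\frac{Z_m}{|x-\y_m|},
\end{equation}
on $\bigwedge^N L^2(\bR^3,\mathbb C^q)$. The charges $Z_m>0$ and the distinct points $\y_m$ are arbitrary. Let $\E_N$ be the bottom of its spectrum and $\I_N=\E_{N-1}-\E_N$ the \emph{ionization energy}. We assume that
\begin{equation}
Z\coloneqq Z_1+\ldots+Z_M\ge 1,\qquad \epsilon_0Z\le N\le Z+C_0,
\label{hyp}
\end{equation}
and put $Q=(Z-N)_++1$. Constants depend only on $M,q,\epsilon_0,C_0$, unless we say otherwise.

For $\nu\ge0$ let $(\rho_\nu,W_\nu)$ be the solution of the Thomas-Fermi equation \cite{LS,L2}
\begin{equation}
\rho_\nu=\varkappa\,(W_\nu)_+^{3/2},\qquad W_\nu=V-\nu-|x|^{-1}*\rho_\nu,\qquad \varkappa=\frac q{6\pi^2}.
\end{equation}
The \emph{chemical potential} $\nu_N$, which we take non-negative, is defined by $\int\rho_{\nu_N}=\min(N,Z)$, and $\rho^\TF=\rho_{\nu_N}$. Under (\ref{hyp}) one has $\nu_N\asymp(Z-N)_+^{4/3}$.

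\begin{theorem}\label{thm-I}
Under assumption \textup{(\ref{hyp})}
\begin{equation}
|\I_N-\nu_N|\le CQ.
\end{equation}
\end{theorem}

Next, let
\begin{equation}
\ell(x)=\min_m|x-\y_m|,\qquad \zeta=\min\bigl(Z^{1/2}\ell^{-1/2},\,\ell^{-2}\bigr),\qquad \cL=\log(2+\zeta\ell).
\end{equation}
The local semiclassical parameter is $1/(\zeta\ell)$; beyond the Thomas-Fermi scale $Z^{-1/3}$ it equals $\ell$.

\begin{theorem}\label{thm-rho}
Assume \textup{(\ref{hyp})}, and let $\rho_\Psi$ be the density of any normalized ground state $\Psi$ of $\mathsf H_N$. Then at every point with $Z^{-1}\le\ell(x)\le C_0Q^{-1/3}$
\begin{gather}
|\rho_\Psi-\rho^\TF|\le C\zeta^2\ell^{-1}\cL^3\le C'\ell^{-5}(1+|\log\ell|)^3,
\label{main-rho}\\
\bigl|\,|x|^{-1}*(\rho_\Psi-\rho^\TF)\bigr|\le C\zeta\ell^{-1}\cL^2 .
\label{main-u}
\end{gather}
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item Under \textup{(\ref{hyp})} the energy is almost convex: $\I_{N+1}\le\I_N+CQ$.
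\item Let $Z$ and $n$ be integers, $1\le n\le Z/2$, and let $\mathcal E^\TF_N$ be the Thomas-Fermi energy. Then
\begin{equation}
\E_{Z-n}-\E_Z=\mathcal E^\TF_{Z-n}-\mathcal E^\TF_Z+O(n^2),
\end{equation}
where the main term is $\asymp n^{7/3}$.
\item For neutral atoms ($M=1$, $\y_1=0$, $N=Z$) and $0<|x|\le\frac12$
\begin{equation}
\limsup_{Z\to\infty}\Bigl|\rho_\Psi(x)-\frac{972\pi}{q^2|x|^6}\Bigr|\le C|x|^{-5}\bigl|\log|x|\bigr|^3 .
\end{equation}
If $R_n$ is a radius with $\int_{|x|>R_n}\rho_\Psi=n$, then for $n\ge C$
\begin{equation}
\limsup_{Z\to\infty}\bigl|R_n-(36\pi/q)^{2/3}n^{-1/3}\bigr|\le Cn^{-2/3}\log^3n .
\end{equation}
\end{enumerate}
\end{corollary}

\begin{remark}
\begin{enumerate}
\item The total energy gives $\I_Z=O(Z^{20/21})$ \cite{SSS}, and $\I_N\sim\nu_N$ for $Z-N\gg Z^{5/7}$ (\cite{Iv1}, Chapter~25). Theorem~\ref{thm-I} gives $\I_N\sim\nu_N$ as soon as $Z-N\to\infty$.

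\item Bounds uniform in $Z$ were proved in Hartree-Fock theory in \cite{So1}, and for $\mathsf H_N$ with $q=2$ in \cite{O1}. By \cite{O1}, $\I_N>0$ implies $N\le Z+CM$, and $\I_Z\asymp1$ for atoms. The leading terms of $\E_{Z-n}-\E_Z$ and $R_n$ for atoms are the theorems of \cite{O2} and \cite{O3}. We add remainder estimates, molecules, individual ionization energies and the pointwise density.

\item The estimate of \cite{Iv4} is in an integral norm. It contains our term $\zeta^2\ell^{-1}$, without the logarithm, and two further terms coming from the total energy. Pointwise upper bounds are proved in \cite{Iv2}; except in the $O(Z^{-1})$-vicinities of the nuclei they are larger than $\rho^\TF$.

\item In the Thomas-Fermi potential of an ion, consecutive levels with a fixed small angular momentum near the Fermi level are $\asymp Q$ apart. So a remainder $o(Q)$ in Theorem~\ref{thm-I} should depend on the shell structure. We do not prove that our remainders are optimal, and we expect that the logarithms can be removed. We do not treat the relativistic case.
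\end{enumerate}
\end{remark}

\begin{remark}
No result of \cite{O1,O2,O3} is used below, but three of our devices appear there: a free number of electrons at a fixed chemical potential, bounds for all states in terms of their excess energy, and conditioning on noisy observations. Comparison with Sommerfeld's solution goes back to \cite{LS,So1}.

The gain in accuracy has three sources. First, we exchange electrons with a Fermi sea through a smooth cut-off, a variant of localization in Fock space (see \cite{Le}); the error is only of the order of the local exchange energy. Second, we observe collective variables of one ball, which costs little. Third, we improve a single barrier for all states and all scales at once, so that errors do not accumulate.
\end{remark}

\emph{Plan of the paper}. In Section~\ref{sect-2} we prove a local energy inequality. In Section~\ref{sect-3} we derive from it the main estimate of the screened potential, Theorem~\ref{thm-screen}. Theorem~\ref{thm-I} is proved in Section~\ref{sect-4}, and Theorem~\ref{thm-rho} and Corollary~\ref{cor} in Section~\ref{sect-5}. Appendix~\ref{sect-A} contains the properties of $W_\nu$ and $-\Delta-W_\nu$.

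We use freely the Lieb-Thirring and Lieb-Oxford inequalities \cite{LSe} and the IMS localization formula. We also use that $\E_n\le\E_{n-1}$, that $\E_n$ is an eigenvalue if this inequality is strict (HVZ theorem), and that it is strict for $n<Z+1$ \cite{Zh}.

\chapter{Local energy inequality}
\label{sect-2}

\section{States and cells}

We let the number of electrons vary and fix instead $\nu\ge\nu_*$. The large constant $\nu_*$ is fixed in the proof of Proposition~\ref{prop-delta}; until then no constant depends on it. Put $W=W_\nu$, $H=-\Delta-W$ and $\bar r=\nu^{-1/4}$. Since $\E_n\ge-CZ^2n^{1/3}$, we can define on the Fock space
\begin{equation}
\K=\bigoplus_{n\ge0}(\mathsf H_n+\nu n)-\min_{n\ge0}(\E_n+\nu n)\ \ge0 .
\end{equation}

A \emph{state} is a normalized vector $\Psi$ in the form domain of some $\mathsf H_n$. We write $\langle\cdot\rangle$ for the expectation in $\Psi$ and call $\delta=\langle\K\rangle$ its \emph{excess}. Let $\gamma$ be its one-particle density matrix, $\rho$ its density, $\rho^{(2)}$ its density of ordered pairs, and $\kappa=\rho^{(2)}-\rho\otimes\rho$. Put
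\begin{equation}
\hat\rho=\sum_j\updelta_{x_j},\quad \xi=\hat\rho-\rho,\quad \hat\sigma=\hat\rho-\rho_\nu,\quad \hat u=-|x|^{-1}*\hat\sigma,
\end{equation}
and $\sigma=\langle\hat\sigma\rangle$, $u=\langle\hat u\rangle$. Thus $\Delta u=4\pi\sigma$. We write $\hat\rho(f)=\sum_jf(x_j)$ and $\D(f)=\iint|x-y|^{-1}f(x)f(y)\,dxdy$.

Our length scale is, inside the system, the screening length:
\begin{equation}
\begin{gathered}
b_m(x)=(|x-\y_m|^2+r_m^2)^{1/2},\qquad r_m=\min(AZ_m^{-1/3},\bar r),\\
b=\min_mb_m,\qquad a=\min(b,\bar r)^2,
\end{gathered}
\end{equation}
with $A$ from (\ref{A-somm}). Note that $|\nabla b|\le1$, $\ell\le b\le\ell+\bar r$, $a\le\bar r^2$ and $a/b\le\bar r$.

The \emph{cell} at $x$ is the ball $B=B_x=B(x,\epsilon_1b(x))$, with $\epsilon_1\le10^{-3}$ from Proposition~\ref{prop-TF}, and $kB$ is its concentric dilate. When a cell is fixed, $a$ and $b$ denote the values at its centre. A function is \emph{admissible} if $|\partial^\alpha f|\le C_\alpha b^{-|\alpha|}$. We fix admissible cut-offs with values in $[0,1]$:
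\[
\varphi\in C_0^\infty(2B),\quad \varphi=1\text{ on }B;\qquad \chi\in C_0^\infty(10B),\quad\chi=1\text{ on }8B .
\]
A cell is \emph{far} if $b\ge C_1\bar r$, and \emph{near} otherwise. By Proposition~\ref{prop-TF}, with a large $C_1$,
\begin{equation}
-\nu\le W\le Cb^{-3}\ell^{-1}\ \text{ everywhere},\qquad W\le-\tfrac34\nu\ \text{ on $12B$ for far cells}.
\label{Wb}
\end{equation}

A \emph{level} of a cell is $\lambda=0$ or, for a near cell, any number with $|\lambda|\le W/2$ on $10B$. Let $P$ be the spectral projector $\uptheta(\lambda-H)$ for near cells, and $P=0$ for far cells. Let $\rho_P$ be its density. By Proposition~\ref{prop-Weyl}, the function $e=\rho_P-\varkappa(W+\lambda)_+^{3/2}$ satisfies
\begin{equation}
\|e\|^2_{L^{6/5}(4B)}+b^{-2}\int_{4B}\rho_P\le Ca^{-5/2}.
\label{weyl}
\end{equation}
For real $s\in C_0^\infty(4B)$ put $\cB(s)=\Tr[(H-\lambda)s\gamma s]-\Tr[s(H-\lambda)Ps]$. Then $\cB(s)\ge0$. For far cells this follows from (\ref{Wb}), and for near cells from the identity
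\begin{equation}
\cB(s)=\Tr[(H-\lambda)_+s\gamma s]+\Tr[(H-\lambda)_-s(1-\gamma)s],
\label{Bpos}
\end{equation}
where $t_\pm=\max(\pm t,0)$.

We split $|x|^{-1}=K_a+Y_a$, where $Y_a=|x|^{-1}e^{-|x|/a}$, and put $\|\mu\|_a^2=\iint K_a(x-y)\,\mu(dx)\mu(dy)$. The Fourier transform of $K_a$ is $4\pi p^{-2}(1+a^2p^2)^{-1}$. Hence $\|\mu\|_a^2\le\D(\mu)$ and
\begin{equation}
\|\nabla K_a*\mu\|+a^{-1}\|Y_a*\mu\|\le C\|\mu\|_a ,
\label{split}
\end{equation}
where $\|\cdot\|$ is the $L^2$-norm. Up to a constant, $\|\cdot\|_a$ is dual to $(\|\nabla f\|^2+a^2\|\Delta f\|^2)^{1/2}$. So, by Hardy's inequality, multiplication by an admissible function supported in $12B$ is bounded for both $\|\cdot\|_a$ and $\D^{1/2}$.

The \emph{local energy} of a state is, with $\lambda=0$,
\begin{equation}
\cF_x=\cB(\varphi)+\langle\|\varphi\hat\sigma\|_a^2\rangle+\int_B|\nabla u|^2 .
\end{equation}
Put $\cF^*=\sup_{x'\in10B}\cF_{x'}$ and $\cT=\int_{10B}(\mathsf t+a^{-2}\rho)$, where $\mathsf t$ is the kinetic energy density.

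\begin{proposition}\label{prop-cover}
For every state and every cell
\begin{gather*}
\langle\|\chi\hat\sigma\|_a^2\rangle+\int_{10B}|\nabla u|^2\le C\cF^*,\qquad \cT\le C(\cF^*+a^{-7/2}),\\
\int_{8B}(\rho^{4/3}+a^{-1}\rho)\le Ca\cT .
\end{gather*}
\end{proposition}

\begin{proof}
We have $\Tr[(-\Delta+a^{-2})\varphi\gamma\varphi]\le2\cB(\varphi)+Ca^{-7/2}$. For far cells this follows from (\ref{Wb}). For near cells it follows from $\cB(\varphi)\ge\Tr[H\varphi\gamma\varphi]$ and the Lieb-Thirring inequality, because $\int_{2B}(W_++a^{-2})^{5/2}\le Ca^{-7/2}$. A partition of unity on $10B$, subordinate to a bounded number of cells, now gives the first two estimates. The last one follows from $\int_{8B}\rho^{5/3}\le C\cT$ and $\rho^{4/3}\le a\rho^{5/3}+a^{-1}\rho$.
\end{proof}

\section{Exchange with a Fermi sea}

Let $0\le s\in C_0^\infty(4B)$, $t=s^2\le\frac12$ and $\tau=s\sqrt{2-t}$. Constants $C_s$ may depend on finitely many of the quantities $\sup b^{|\alpha|}|\partial^\alpha s|$. Put
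\begin{gather}
\cY(s)=\iint Y_a(x-y)\tau(x)\tau(y)\kappa(x,y)\,dxdy,\\
\Gamma(s)=\Bigl\langle\iint\frac{(\tau(x)-\tau(y))^2+(t(x)-t(y))^2}{2|x-y|}\,\xi(dx)\xi(dy)\Bigr\rangle .
\label{Gamma}
\end{gather}

\begin{proposition}\label{prop-glue}
For every state, cell and level, $\cY(s)\ge-Ca\cT$ and
\begin{multline}
\cB(s)-\int t(u-\lambda)(\rho-\rho_P)+\tfrac12\langle\|\tau\xi\|_a^2\rangle+\tfrac12\cY(s)\\
\le\delta+\tfrac12\D\bigl(t(\rho-\rho_P)\bigr)+\tfrac12|\Gamma(s)|+C_s(a\cT+a^{-5/2}).
\label{glue}
\end{multline}
\end{proposition}

\begin{proof}
(a) The first estimate follows the arguments of \cite{L1,FL,Ba}. With $g_{z,r}(x)=e^{-|x-z|^2/r^2}$,
\[
Y_a(x-y)=c\int_0^\infty e^{-r^2/2a^2}\frac{dr}{r^5}\int g_{z,r}(x)g_{z,r}(y)\,dz .
\]
Let $f=\tau g_{z,r}\in[0,1]$ and $n=\int f\rho$. Then $\iint f(x)f(y)\kappa\ge-\min(n,n^2)$, since the variance of $\hat\rho(f)$ and $\rho^{(2)}$ are both non-negative. Further, $n\le Cr^3\cM(\tau\rho)(z)$, where $\cM$ is the maximal function. Integration in $r$ gives $\cY(s)\ge-C\int\cM(\tau\rho)^{4/3}\ge-C\int_{4B}\rho^{4/3}$.

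(b) Let $\bar s=\sqrt{1-t}$. On two copies of the one-particle space, with annihilation operators $\cc_1,\cc_2$, take the product of $\Psi$ and the gauge-invariant quasi-free state with density matrix $\chi P\chi$. The operators $\bar s(x)\cc_1(x)+s(x)\cc_2(x)$ satisfy the canonical anticommutation relations. Restriction to them defines a mixed state on the Fock space with
\begin{gather*}
\tilde\gamma=\bar s\gamma\bar s+sPs,\qquad \tilde\sigma=\sigma-t(\rho-\rho_P),\\
\tilde\kappa=(1-t(x))(1-t(y))\kappa-|(sPs)(x,y)|^2-2\Re\,(\bar s\gamma\bar s)(x,y)\overline{(sPs)(x,y)},
\end{gather*}
where spins are summed. The last two terms contribute non-positively to the Coulomb energy, because $|x|^{-1}$ is positive definite and $\gamma,P\ge0$.

In any state $\langle\K\rangle=\Tr[H\gamma]+\frac12\D(\sigma)+\frac12\iint|x-y|^{-1}\kappa+\mathrm{const}$. The new state has non-negative excess. Therefore
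\begin{multline*}
\Tr[Hs(\gamma-P)s]-\int tu(\rho-\rho_P)+\frac12\iint\frac{t(x)+t(y)-t(x)t(y)}{|x-y|}\,\kappa\\
\le\delta+\tfrac12\D\bigl(t(\rho-\rho_P)\bigr)+\int(|\nabla s|^2+|\nabla\bar s|^2)\rho .
\end{multline*}
By the IMS formula the first term equals $\cB(s)+\lambda\int t(\rho-\rho_P)-\int|\nabla s|^2\rho_P$. Since $\tau^2=2t-t^2$,
\[
t(x)+t(y)-t(x)t(y)=\tau(x)\tau(y)+\tfrac12(\tau(x)-\tau(y))^2+\tfrac12(t(x)-t(y))^2 .
\]
Also $\kappa=\langle\xi\otimes\xi\rangle-\rho(x)\updelta(x-y)$. So the double integral equals
\[
\langle\|\tau\xi\|_a^2\rangle-a^{-1}\int\tau^2\rho+\cY(s)+\Gamma(s).
\]
It remains to use $b^{-2}\le a^{-1}$, (\ref{weyl}) and Proposition~\ref{prop-cover}.
\end{proof}

\chapter{Estimates of the potential}
\label{sect-3}

Put $\cD=a^{-5/2}+\delta$. The goal of this section is the following.

\begin{theorem}\label{thm-screen}
For $\nu\ge\nu_*$, every state and every cell
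\begin{gather}
b^{-2}\int_{12B}u^2+\cF^*+a\cT\le C\cD,
\label{screen}\\
\iint_{B\times B}Y_a(x-y)\rho^{(2)}(x,y)\,dxdy\le C\cD\,|\log a| .
\label{pairs}
\end{gather}
\end{theorem}

In a near cell, with $\delta=O(b^{-5})$, this says that $u$ is of order $b^{-3}$, while the natural size of $W$ is $b^{-4}$.

\section{Barrier}

For $L\ge1$ and a state with excess $\delta$ let $\Theta=\Theta_1+\Theta_2$, where
\begin{equation}
\Theta_1=L\sum_mb_m^{-3},\qquad\Theta_2=L\bigl(\delta+C_2(L^5+\bar r^{-5})\bigr)^{1/2}\sum_mb_m^{-1/2}.
\end{equation}
This function is concave in $\delta$, and on $4B_x$ it differs from $\Theta(x)$ by less than $2\%$. Put
\begin{equation}
\cA=b\,\Theta(x)^2\asymp L^2(\cD+L^5).
\label{cA}
\end{equation}

\begin{proposition}\label{prop-barrier}
There are $C_2$ and $\epsilon_2\in(0,0.1)$, independent of $L$, with the following property. Every cell has levels $\pm\lambda$, with $0\le\lambda\le\frac34\Theta_1(x)$, such that on $4B$, for all $\delta$,
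\[
\Delta\Theta\le S_\pm-\epsilon_2(\epsilon_1b)^{-2}\Theta(x),\qquad S_\pm\coloneqq\pm4\pi\varkappa\bigl((W\pm\lambda)_+^{3/2}-W_+^{3/2}\bigr).
\]
\end{proposition}

\begin{proof}
Differentiation gives $\Delta b_m^{-3}\le6b_m^{-5}$ and $\Delta b_m^{-1/2}\le-\frac14b_m^{-5/2}$. Hence, pointwise,
\[
\Delta\Theta_1\le6b^{-2}\Theta_1,\qquad\Delta\Theta_2\le-(4M)^{-1}b^{-2}\Theta_2 .
\]

Let $b(x)\le\epsilon\min(L^{-1},\bar r)$ with a small constant $\epsilon$. At any point of $10B$, an index $m$ with $b_m=b$ has $r_m=AZ_m^{-1/3}$. By (\ref{A-somm}) and (\ref{A-teller}), $W\ge0.98c_{\mathsf S}b^{-4}$ there, and so $4\pi\varkappa W^{1/2}\ge11.8\,b^{-2}$. Take $\lambda=\frac34\Theta_1(x)\le M\epsilon b^{-4}$. Then $\pm\lambda$ are levels, and on $4B$
\[
S_\pm\ge4\pi\varkappa W^{1/2}\lambda\ge8b(x)^{-2}\Theta_1(x),\qquad\Delta\Theta_1\le7b(x)^{-2}\Theta_1(x).
\]

For all other cells take $\lambda=0$. If $C_2$ is large, then $\Theta_2\ge48M\Theta_1$ on $4B$, and $\Delta\Theta\le-(8M)^{-1}b^{-2}\Theta_2$.
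\end{proof}

Let $\|\cdot\|_B$ be the $L^2$-norm for the normalized measure on $B$, and let $\epsilon_3\le1$ be a constant to be chosen below. We consider two conditions, each imposed on \emph{all states and all cells}:
\begin{gather}
\|(|u|-\Theta)_+\|_{B_x}\le\epsilon_3\Theta(x),
\label{H1}\\
\cF_x\le\Lambda\cA .
\label{H2}
\end{gather}

For a fixed system and a fixed $\nu$, the kinetic energy, the repulsion and the number of electrons are $O(1+\delta)$. By the Lieb-Oxford inequality so are $\D(\sigma)$, $\|u\|^2_{L^6}$ and $\cF_x$, uniformly in $x$. Hence (\ref{H1}) holds for some $L$, and for each $L$ (\ref{H2}) holds for some $\Lambda\ge1$. At this point both numbers depend on the system.

Let us draw two consequences of (\ref{H1}). First, $\int_{12B}u^2\le Cb^2\cA$, and testing $\Delta u=4\pi\sigma$ with a cut-off gives
\begin{equation}
\int_{11B}\rho\le C\bigl(b^{-3}+b\,\Theta(x)\bigr).
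\label{gauss}
\end{equation}

Second, for $y\in8B$ we write $\hat u(y)=\uin(y)+U_y$, where $\uin=-|x|^{-1}*(\chi\hat\sigma)$. The \emph{exterior potential} $U_y$ is harmonic in $y$. Let $\varpi_y$ be a radial mollifier of radius $\epsilon_1b$, centred at $y$. Then
\begin{equation}
U_{x'}=\int_{5B}\varpi_y(x')U_y\,dy\quad(x'\in4B),\qquad U_y=-\frac1{4\pi}\int\hat u\;\Delta\frac{1-\chi}{|\cdot-y|}\quad(y\in5B).
\label{U}
\end{equation}
The last kernel is $O(b^{-3})$ and is supported in $10B$. So (\ref{H1}) bounds $\langle U_y\rangle$ in every state. Consequently, with $\Theta$ and $\cD$ computed for any one value of $\delta$, we have an inequality between quadratic forms:
\begin{equation}
\pm U_y\le\cQ\coloneqq C\Theta(x)(1+\K/\cD).
\label{Uform}
\end{equation}
We never estimate $\langle U_y^2\rangle$, which involves the fluctuations of the whole core.

\section{Conditioning}

The term $\Gamma$ in (\ref{glue}) need not be small. We make it small by a measurement which hardly changes the excess. Quantities computed in a state $\Psi'$ are primed.

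\begin{proposition}\label{prop-cond}
Assume \textup{(\ref{H1})} and \textup{(\ref{H2})}. Let $0<\varepsilon<1$ and let $\nu$ be large, depending on $\varepsilon$. Then for every state $\Psi$ and every cell there is a random state $\Psi'$ such that
\begin{gather}
\bE|\Psi'|^2=|\Psi|^2,\qquad\cF_x\le\bE\cF'_x,\qquad\bE\delta'\le\delta+\varepsilon a^{-5/2},
\label{cond1}\\
\bE|\Gamma'(s)|\le C_s\varepsilon\Lambda\cA\qquad\text{for all }s.
\label{cond2}
\end{gather}
\end{proposition}

\begin{proof}
Here $\Theta=\Theta(x)$. Sobolev norms are taken on the torus $[-\pi,\pi]^3$ in the variable $(\cdot-x)/b$.

(a) Let $\{e_i\}$ be the real trigonometric orthonormal basis of $H^5$, so that $\sum\|e_i\|_{C^1}<\infty$. Let $\tilde\chi\in C_0^\infty(11B)$ be admissible and equal to $1$ on $10B$. With a small $\varepsilon'$ put
\[
X_i=(\varepsilon'b\Theta)^{-1}\hat\rho(\tilde\chi e_i),\qquad G_Y=\exp\Bigl(\tfrac12\sum Y_iX_i-\tfrac14\sum X_i^2\Bigr).
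\]
Let $dY$ be the product of standard Gaussian measures. Draw $Y$ with the law $\|G_Y\Psi\|^2dY$ and put $\Psi'=G_Y\Psi/\|G_Y\Psi\|$. In other words, we observe each $X_i$ with an independent standard normal error $Y_i-X_i$, and $|\Psi'|^2$ is the conditional law of the configuration.

We have $\int G_Y^2\,dY=1$ and $\int|\nabla G_Y|^2dY=\frac14\sum|\nabla X_i|^2$. By the IMS formula, (\ref{gauss}) and $\Theta\ge b^{-3}$,
\[
\bE\delta'-\delta=\tfrac14\sum\langle|\nabla X_i|^2\rangle\le C\frac{b^{-3}+b\Theta}{(\varepsilon'b^2\Theta)^2}\le C\varepsilon'^{-2}(b^{-1}+1)\le\frac{C}{\varepsilon'^2\nu}\,a^{-5/2}.
\]
The same formula shows that the local kinetic energy does not decrease on average. The other terms of $\cF_x$ are convex in $|\Psi|^2$. This proves (\ref{cond1}).

(b) A real $g\in C_0^\infty(10B)$ equals $\tilde\chi\sum c_ie_i$ with $|c|=\|g\|_{H^5}$. Hence
\begin{equation}
\hat\rho(g)=(\text{a function of }Y)+v\,\mathsf n,\qquad v=\varepsilon'b\Theta\|g\|_{H^5},
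\label{noise}
\end{equation}
where $\mathsf n=|c|^{-1}\sum c_i(X_i-Y_i)$ is standard normal. So the mean conditional variance of $\hat\rho(g)$ is at most $v^2$.

The family $\mathsf nG_Y$ is also a quadratic partition of unity, and $\int|\nabla(\mathsf nG_Y)|^2dY\le\frac34\sum|\nabla X_i|^2$. Therefore $\bE\cQ[\Psi']+\bE\cQ[\mathsf n\Psi']\le C\Theta$. By (\ref{Uform}),
\[
|\langle\mathsf nU_y\rangle'|\le\cQ[\mathsf n\Psi']^{1/2}\cQ[\Psi']^{1/2}.
\]
Also $\bE(\langle U_y\rangle')^2\le C\bE\Theta'^2\le C\Theta^2$. Thus the conditional covariance satisfies
\begin{equation}
\bE\bigl|\operatorname{Cov}'(\hat\rho(g),U_y)\bigr|\le Cv\Theta .
\label{cov}
\end{equation}

(c) In (\ref{Gamma}) write $\xi'=\mu+(1-\chi)\xi'$ with $\mu=\chi\xi'$. If $y\notin8B$, the kernel equals $t(x)/|x-y|$. So the exterior-exterior term vanishes, and by (\ref{U}) the mixed terms equal
\[
-2\int_{5B}\operatorname{Cov}'\bigl(\hat\rho(t\varpi_y),U_y\bigr)\,dy .
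\]
By (\ref{cov}) they contribute at most $C_s\varepsilon'\cA$.

The kernel $(f(x)-f(y))^2/|x-y|$ belongs to $4\pi[f,[f,(-\Delta)^{-1}]]$, which is locally a pseudodifferential operator of order $-4$. So the remaining term is at most $C_sb^{-1}\langle\|\mu\|^2_{H^{-2}}\rangle'$. The frequencies $|p|>R$ contribute to $\|\mu\|^2_{H^{-2}}$ at most $C(R^{-2}+a^2b^{-2})\,b\|\mu\|_a^2$, and
\[
\bE\langle\|\mu\|_a^2\rangle'\le\langle\|\chi\hat\sigma\|_a^2\rangle\le C\Lambda\cA .
\]
To the frequencies $|p|\le R$ we apply (\ref{noise}). Altogether
\[
\bE|\Gamma'(s)|\le C_s\bigl(\varepsilon'+C_R\varepsilon'^2+(R^{-2}+\bar r^2)\Lambda\bigr)\cA .
\]
We choose $R$, then $\varepsilon'$, and then take $\nu$ large.
\end{proof}

\begin{proposition}\label{prop-cacc}
For $\nu\ge\nu_*$, condition \textup{(\ref{H1})} implies \textup{(\ref{H2})} with $\Lambda\le C$. It also implies \textup{(\ref{pairs})} with $\cA$ in place of $\cD$. The constants do not depend on $L$.
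\end{proposition}

\begin{proof}
Let $\Lambda\ge1$ be the least constant in (\ref{H2}). We use (\ref{glue}) with $\lambda=0$ and $s=\theta^{1/2}\varphi$. Here $\rho-\rho_P=\frac1{4\pi}\Delta u-e$. By integration by parts, Sobolev's inequality and (\ref{weyl}),
\[
-\int t\,u(\rho-\rho_P)=\frac\theta{4\pi}\bigl(\|\nabla(\varphi u)\|^2-\|u\nabla\varphi\|^2\bigr)+\theta\int\varphi^2ue\ge\frac\theta{8\pi}\|\nabla(\varphi u)\|^2-C\cA .
\]
The identity $\varphi\Delta u=\Delta(\varphi u)-2\nabla\cdot(u\nabla\varphi)+u\Delta\varphi$ gives
\[
\D(\varphi\sigma)+\theta^{-2}\D\bigl(t(\rho-\rho_P)\bigr)\le C\bigl(\|\nabla(\varphi u)\|^2+\cA\bigr).
\]
Fix $\theta$ so small that the $\D$-term in (\ref{glue}) is absorbed. Since $\varphi$ is an admissible multiple of $\tau$, every state satisfies
\[
\cF_x+|\cY(s)|+\D(\tau\sigma)\le C\bigl(\cA+a\Lambda\cA+|\Gamma(s)|\bigr).
\]
Apply this to $\Psi'$ and average. As $\bE\cA'\le C\cA$, we get $\cF_x\le C(1+(\bar r^2+\varepsilon)\Lambda)\cA$. For small $\varepsilon$ and large $\nu_*$ this gives $\Lambda\le C+\Lambda/2$.

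The quantity $\iint Y_a\tau(x)\tau(y)(\kappa+\sigma\otimes\sigma)$ is affine in $|\Psi|^2$, so the same averaging bounds it by $C\cA$. Since $Y_a$ is positive definite, $\cY(s)\le C\cA$. By convexity $\D(\tau\sigma)\le C\cA$. Finally, (\ref{Wb}) gives $\iint_{2B\times2B}Y_a\,\rho_\nu\otimes\rho_\nu\le Ca^{-5/2}|\log a|$. As $\rho^{(2)}=\kappa+(\sigma+\rho_\nu)\otimes(\sigma+\rho_\nu)$, the second statement follows.
\end{proof}

\section{Lowering the barrier}

For small $t$, inequality (\ref{glue}) says approximately that $(u-\lambda)(\rho-\rho_P)\ge0$. This is enough for a maximum principle. In the next lemma functions are defined, and norms are taken, on $B(0,4)$.

\begin{lemma}\label{lemma-max}
For any $C',\epsilon'>0$ there are $\epsilon''>0$ and finitely many $\varphi_i\in C_0^\infty(B(0,4))$, $0\le\varphi_i\le1$, with the following property. Let
\begin{gather*}
\|\Theta\|_{C^3}+\|S\|_{L^4}+\|v\|_{H^1}\le C',\qquad|\Theta-1|\le0.02,\qquad0\le\lambda\le\tfrac34,\\
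\Delta\Theta\le S-\epsilon_2,\qquad\|(v-\Theta)_+\|\le\epsilon_2/4,
\end{gather*}
and let for all $i$
\begin{equation}
\int\nabla\bigl(\varphi_i^2(v-\lambda)\bigr)\cdot\nabla v+\int\varphi_i^2(v-\lambda)S\le\epsilon'' .
\label{test}
\end{equation}
Then $\|(v-(1-\epsilon_2/5)\Theta)_+\|_{L^2(B(0,1))}\le\epsilon'$.
\end{lemma}

\begin{proof}
Suppose not. Take a $C^1$-dense sequence of test functions, and counterexamples for its first $n$ terms with $\epsilon''=1/n$. Along a subsequence $\lambda$ converges, $\Theta$ converges in $C^2$, $S$ weakly in $L^4$, and $v$ weakly in $H^1$. By lower semicontinuity the limit $w=v-\lambda$ satisfies
\begin{equation}
\int\nabla(tw)\cdot\nabla w+\int twS\le0
\label{limit}
\end{equation}
for all smooth compactly supported $t\ge0$. In particular $\Delta w^2\ge2wS\in L^{12/5}$, so $w$ is locally bounded. Then (\ref{limit}) extends to bounded compactly supported $t\ge0$ in $H^1$.

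Put $\tilde\Theta=\Theta-\frac16\epsilon_2(4-|x|^2)$. Then $\Delta\tilde\Theta\le S$ and $\tilde\Theta\ge\lambda+0.1$. For $0\le\phi\in C_0^\infty$ take
\[
t=\phi\,j/\max(w,0.1),\qquad j=\min\bigl(n(v-\tilde\Theta)_+,1\bigr).
\]
Then $tw=\phi j$, and (\ref{limit}) gives $\int\nabla(\phi j)\cdot\nabla(v-\tilde\Theta)\le0$. We drop the non-negative term containing $\nabla j$ and let $n\to\infty$. It follows that $(v-\tilde\Theta)_+$ is subharmonic.

For $|x|\ge2$ this function does not exceed $(v-\Theta)_+$. By the mean value inequality it is at most $\epsilon_2/4$ on $|x|=3$, hence also inside. So $v\le\Theta-\epsilon_2/4\le(1-\epsilon_2/5)\Theta$ on $B(0,1)$. This contradicts the strong $L^2$-convergence of the counterexamples.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-screen}]
We rescale a cell to the unit ball and divide $u$, $\Theta$ and $\lambda$ by $\Theta(x)$. Fix $\epsilon_3$ so small that (\ref{H1}) implies $\|(|u|-\Theta)_+\|_{L^2(B(0,4))}\le\epsilon_2/4$ after this rescaling. Suppose that (\ref{H1}) holds for some large $L$.

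Fix a state and a cell, and take $\Psi'$ from Proposition~\ref{prop-cond}. We apply Lemma~\ref{lemma-max}, with $\epsilon'=\epsilon_3/16$, to $v=\pm u'/\Theta'(x)$ and the rescaled $S_\pm$. By Propositions~\ref{prop-barrier} and~\ref{prop-cacc}, and since $0\le S_\pm\le C\lambda b^{-3/2}\ell^{-1/2}$, all its hypotheses except (\ref{test}) hold with a constant $C'$.

Use (\ref{glue}) for $\Psi'$, the level $\pm\lambda$ and $s_i=\theta^{1/2}\varphi_i$. Now $4\pi(\rho'-\rho_P)=\Delta u'\mp S_\pm-4\pi e$. The $\D$-term is at most $C\theta^2\cA'$. By (\ref{weyl}) and (\ref{cA}), the term containing $e$ on the left is at most $C\theta L^{-1}\cA'$. So the left-hand side of (\ref{test}) does not exceed
\[
C\Bigl(\theta+L^{-1}+\theta^{-1}\bigl(L^{-2}+\bar r^2+|\Gamma'(s_i)|/\cA'\bigr)\Bigr).
\]
We fix $\theta$ small. Then there are constants $L_0$, $\nu_*$ and $\epsilon_4>0$ such that, for $L\ge L_0$, (\ref{test}) holds on the event $\sum_i|\Gamma'(s_i)|\le\epsilon_4\cA'$. On this event
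\begin{equation}
\|(|u'|-(1-\epsilon_2/5)\Theta')_+\|_B\le\tfrac18\epsilon_3\Theta'(x).
\label{good}
\end{equation}

Outside this event the left-hand side of (\ref{good}) is, by (\ref{H1}), at most
\[
C\Theta'(x)\le C\Bigl(\sum_i|\Gamma'(s_i)|/(\epsilon_4b)\Bigr)^{1/2}.
\]
By (\ref{cond2}) the mean of this bound is at most $C\varepsilon^{1/2}\Theta(x)$. Further, $|u|\le\bE|u'|$, and by concavity $\bE\Theta'\le(1+C\varepsilon^{1/2})\Theta$ on $B$. For small $\varepsilon$ averaging therefore gives
\[
\|(|u|-(1-\epsilon_2/10)\Theta)_+\|_B\le\tfrac12\epsilon_3\Theta(x).
\]

Replacing $L$ by $L'<L$ multiplies $\Theta$ by at least $(L'/L)^{7/2}$. So (\ref{H1}) holds with $(1-\epsilon_2/10)^{2/7}L$ in place of $L$. After finitely many steps it holds with some $L\le L_0$. Then $\cA\asymp\cD$, and Propositions~\ref{prop-cover} and~\ref{prop-cacc} complete the proof.
\end{proof}

From now on (\ref{Uform}) takes the form
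\begin{equation}
\pm U_y\le\cQ_E\coloneqq C(E/b)^{1/2}(1+\K/E)\qquad\text{for all }E\ge a^{-5/2},\ y\in5B.
\label{QE}
\end{equation}
The same inequality holds for $\fint_B\hat u$.

\chapter{Ionization energy}
\label{sect-4}

\section{Adding and removing an electron}

Let $\Psi$ be a real $n$-particle state with $\K\Psi=\delta\Psi$. Let $\cc(x)$ be the annihilation operator of one spin component, $\cc(f)=\int\bar f\cc$ and $\cc^*(f)=\cc(f)^*$. The vector-valued function $\psi(x)=\cc(x)\Psi$ belongs to $H^2$, so it is continuous, and
\begin{equation}
\bigl(-\Delta_x-W(x)-\hat u(x)+\K-\delta\bigr)\psi(x)=0 .
\label{psi}
\end{equation}

Consider a cell with $b\le C\bar r$, so that $a\asymp b^2$ and $\cD\asymp b^{-5}+\delta$. For $f\in H^2(\bR^3)$ supported in $2B$ put
\begin{gather*}
Jf=\cc^*(f)\Psi+\cc(\bar f)\Psi,\qquad Rf=\A(f)^*\Psi+\A(\bar f)\Psi,\\
\A(f)=\int\bar f(x)\,\uin(x)\cc(x)\,dx,\qquad\Xi(x)=\langle\uin(x)^2\rangle+a^{-2}+a\rho(x).
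\end{gather*}
Let $\varsigma=\pm1$ on the sectors with $n\pm1$ particles. The operators $U_y$ commute with $\cc(x)$ for $x\in8B$. Commuting $\K$ with $\cc^*(f)$ and $\cc(\bar f)$, and using (\ref{U}), we get
\begin{equation}
\varsigma(\K-\delta)Jf=JHf-Rf-\int_{5B}U_yJ(\varpi_yf)\,dy .
\label{eom}
\end{equation}

Since $\Psi$ is real, scalar products of such vectors are expectations of anticommutators. In particular $J$ is an isometry, and with $f_p=e^{ip\cdot x}f$
\begin{equation}
\begin{gathered}
(Jg,U_yJf)=\langle U_y\rangle(g,f),\\
(Jg,Rf)=\int\bar gf\,\langle\uin\rangle+\int\bigl(\cc(f_p)\Psi,\cc(g_p)\Psi\bigr)\frac{dp}{2\pi^2p^2}.
\end{gathered}
\label{first}
\end{equation}
Here scalar products are antilinear in the first argument, and we used $\cc(y)\uin(x)=(\uin(x)-|x-y|^{-1})\cc(y)$.

\begin{proposition}\label{prop-R}
We have $\int_{2B}\Xi\le Cb^2\cD$ and
\begin{gather}
\|Rf\|\le C\|\Xi^{1/2}f\|,
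\label{R}\\
\|\K^{1/2}Jf\|^2\le C\|f\|\bigl(\cD\|f\|+\|\Delta f\|+\|Wf\|+\|\Xi^{1/2}f\|\bigr).
\label{KJ}
\end{gather}
\end{proposition}

\begin{proof}
The first estimate follows from (\ref{split}), (\ref{screen}) and Sobolev's inequality.

Next, $\|Rf\|^2$ is the expectation of
\begin{multline*}
\A(f)\A(f)^*+\A(f)^*\A(f)=\int|f|^2(\uin)^2\\
+\iint\bar f(x)f(y)\,\cc^*(y)\Bigl(\frac{\uin(x)+\uin(y)}{|x-y|}-\frac1{|x-y|^2}\Bigr)\cc(x)\,dxdy .
\end{multline*}
The kernel $|x-y|^{-2}$ is positive definite, so
\[
\|Rf\|^2\le\int|f|^2\langle(\uin)^2\rangle+C\int\|\cc(f_p)\Psi\|\,\|Rf_p\|\frac{dp}{p^2}.
\]
For $|p|\le1/a$ we use $\|\cc(f_p)\Psi\|\le\|f\|$. For $|p|\ge1/a$ we use the Cauchy inequality and
\begin{equation}
\int\|\cc(f_p)\Psi\|^2dp\le(2\pi)^3\int|f|^2\rho .
\label{planch}
\end{equation}
The number $X=\sup_p\|Rf_p\|$ is finite, because $f$ is bounded and $|x|^{-1}\in L^2_{\mathrm{loc}}$. Applying our estimate to every $f_p$ gives $X^2\le\|\Xi^{1/2}f\|^2+CX\|\Xi^{1/2}f\|$. This proves (\ref{R}).

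Finally, multiply (\ref{eom}) by $\varsigma Jf$. Since $U_y$ is bounded on each sector, (\ref{KJ}) holds with some best constant $C''$, possibly depending on the system. By (\ref{QE}), $\pm U_y\le\epsilon\K+C_\epsilon\cD$ for any $\epsilon>0$. Replacing $f$ by $b^3\varpi_yf$ increases the right-hand side of (\ref{KJ}) at most by a constant factor. So the same computation gives $C''\le C\epsilon C''+C_\epsilon$.
\end{proof}

\section{Fixed number of electrons}

Let $\delta_n\ge0$ be the bottom of $\K$ on the $n$-particle sector, and let $\delta_{\bar n}=0$. We do not know that $\E_n$ is convex, so we have to move from $\bar n$ to $N$ step by step.

\begin{proposition}\label{prop-number}
$|\bar n-\int\rho_\nu|\le C\nu^{1/2}$.
\end{proposition}

\begin{proof}
Either $\bar n=0$ or $\E_{\bar n-1}\ge\E_{\bar n}+\nu$. So there is an $\bar n$-particle state with $\K\Psi=0$. Take $\phi$ equal to $0$ for $b\le2C_1\bar r$ and to $1$ for $b\ge3C_1\bar r$, with $|\partial^\alpha\phi|\le C_\alpha\bar r^{-|\alpha|}$.

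On a far cell $\hat u$ is subharmonic. Hence $\hat u(x)\le\fint_{B_x}\hat u\le\nu/4+\K$ by (\ref{QE}). We multiply (\ref{psi}) by $\phi^2\psi$, sum over spins, and use (\ref{Wb}) and (\ref{screen}):
\[
\tfrac12\nu\int\phi^2\rho\le\int|\nabla\phi|^2\rho\le C\bar r^{-5}.
\]
Also $\phi\rho_\nu=0$, and $|\int(1-\phi^2)\sigma|=\frac1{4\pi}|\int u\,\Delta\phi^2|\le C\bar r^{-2}$.
\end{proof}

\begin{proposition}\label{prop-step}
Let $\nu_*\le\nu\le C_3Z^{4/3}$, with $C_3$ from Proposition~\ref{prop-TF}. Let $\E_n$ be an eigenvalue and $\delta_n\le\epsilon\nu^{7/4}$, where $\epsilon$ is a small constant. Then
\begin{equation}
\delta_{n\pm1}\le\delta_n+C\nu^{1/8}(\nu^{5/4}+\delta_n)^{1/2}.
\label{step}
\end{equation}
\end{proposition}

\begin{proof}
Take a real $n$-particle ground state and the cell of Proposition~\ref{prop-TF}(iii). Put $\lambda=C'(\cD/\bar r)^{1/2}$ with a large constant $C'$. Then $C'\nu^{3/4}\le\lambda\le\nu/4$, if $\epsilon$ is small and $\nu_*$ is large.

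Let $v_j$ be real orthonormal eigenfunctions of the scalar operator $H$, spanning its spectral subspace for $(\lambda,2\lambda]$ in the case of the upper sign, and for $(-2\lambda,-\lambda]$ in the case of the lower sign. By Proposition~\ref{prop-Weyl}, $\sum v_j^2\asymp\nu^{1/2}\lambda$ on $4B$. Put $f_j=\varphi v_j$ and $n_0=\sum\|f_j\|^2\asymp\lambda\bar r$.

Let $\Pi$ project onto the sector $n\pm1$. By (\ref{Bpos}) at the level $0$,
\[
\sum_j\|(1-\Pi)Jf_j\|^2\le\cB(\varphi)/\lambda\le C\cD/\lambda\le n_0/2 .
\]
Hence $\sum\|\Pi Jf_j\|^2\ge n_0/2$.

The equation for $v_j$ gives $\sum\int_{2B}|\nabla v_j|^2\le C\nu n_0$, so $\sum\|Hf_j\|^2\le C\lambda^2n_0$. By Proposition~\ref{prop-R}, $\sum\|\Xi^{1/2}f_j\|^2\le C\lambda^2n_0$ and
\[
\sum_j\bigl(\|\K^{1/2}Jf_j\|^2+\|\K^{1/2}J(b^3\varpi_yf_j)\|^2\bigr)\le C\cD n_0 .
\]
Now (\ref{eom}) and (\ref{QE}) with $E=\cD$ give $\sum_j(\Pi Jf_j,(\K-\delta_n)\Pi Jf_j)\le C\lambda n_0$. So $\delta_{n\pm1}-\delta_n\le C\lambda$.
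\end{proof}

\begin{proposition}\label{prop-delta}
Assume \textup{(\ref{hyp})} and let $\nu=\max(\nu_N,\nu_*)\asymp Q^{4/3}$. Then
\begin{equation}
\delta_N\le C\nu^{5/4},\qquad|\delta_{N\pm1}-\delta_N|\le C\nu^{3/4}.
\label{deltas}
\end{equation}
\end{proposition}

\begin{proof}
If $\nu>C_3Z^{4/3}$, then $\nu=\nu_*$, both $Z$ and $N$ are bounded, and there is nothing to prove. So let $\nu\le C_3Z^{4/3}$.

A step (\ref{step}) increases $(\nu^{5/4}+\delta_n)^{1/2}$ by at most $C\nu^{1/8}$. So during $O(\nu^{1/2})$ steps starting from $\bar n$ we keep $\delta_n\le C\nu^{5/4}$. We fix $\nu_*$ so large that this is less than $\epsilon\nu^{7/4}$. A step down is always possible: if $\E_n$ is not an eigenvalue, then $\delta_{n-1}=\delta_n-\nu$.

Let $\nu=\nu_N$. Then $N<Z$, so $\E_n$ is an eigenvalue for $n\le N+1$. By Proposition~\ref{prop-number} we can reach $N$ and $N\pm1$. Then we apply (\ref{step}) in both directions.

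Let $\nu=\nu_*>\nu_N$. Then $N\ge\int\rho_\nu\ge Z-C\nu^{3/4}$. So $\bar n-C\nu^{1/2}\le N\le\bar n+C\nu^{3/4}$. We step down as before, and step up using $\delta_{n+1}\le\delta_n+\nu_*$. Thus $\delta_N$ and $\delta_{N\pm1}$ are bounded.
\end{proof}

Since $\I_N=\nu+\delta_{N-1}-\delta_N$ and $|\nu-\nu_N|\le\nu_*$, Theorem~\ref{thm-I} is proved.

\chapter{Electronic density}
\label{sect-5}

We keep $\nu=\max(\nu_N,\nu_*)$. The real and imaginary parts of a ground state lie in the same eigenspace and their densities add, so we may assume that $\Psi$ is real.

Fix a point $x_0$ in the range of Theorem~\ref{thm-rho}; this range may be enlarged by any constant factor. Let $B=B_{x_0}$ and $r=|x-x_0|$. We take $\ell$, $\zeta$, $\cL$, $b$ at $x_0$ and put $F=\zeta^2/\ell$. Then
\begin{equation}
\ell\le b\le C\bar r,\quad\zeta\ge cb^{-2},\quad\zeta\ell\ge c,\quad\zeta\ell^2\le1,\quad\cD\asymp b^{-5}\le CF\ell/b .
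\label{sizes}
\end{equation}

\section{Fluctuations near a point}

\begin{proposition}\label{prop-Xi}
With $B'=B(x_0,\epsilon_1\ell/4)$,
\begin{equation}
\int_B\frac\Xi{r^2}\le Cb^{-5}|\log a|,\qquad\int_{B'}\frac\Xi{r^2}\log\frac\ell r\le CF\cL^2 .
\label{Xi}
\end{equation}
\end{proposition}

\begin{proof}
(a) By Hardy's inequality and $|\nabla\sqrt\rho|^2\le\mathsf t$,
\begin{equation}
\int_{8B}\rho\,r^{-2}\le C\cT\le Cb^{-7}.
\label{hardy}
\end{equation}
So for the first estimate only the term $\langle(\uin)^2\rangle$ of $\Xi$ needs attention. By (\ref{split}) and Hardy's inequality, the zone $r\ge a$ contributes $O(b^{-5})$.

For $r\le2a$ we have $\uin=\hat u_0+h$, where $\hat u_0$ is generated by the part of $\hat\sigma$ in $\{r\le2a\}$ and $h$ is harmonic. Since $\int_{r\le a}h^2r^{-2}\le C\int_{a\le r\le2a}h^2r^{-2}$, it remains to estimate $\int\hat u_0^2r^{-2}$. If $|y-x_0|\asymp s\le s'\asymp|y'-x_0|$, then
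\[
\int\frac{dx}{|x-y|\,|x-y'|\,r^2}\le\frac{C}{s'}\Bigl(1+\log\frac{s'}s\Bigr)\le\frac{C}{\sqrt{ss'}}\Bigl(\frac s{s'}\Bigr)^{1/4}.
\]
By Schur's test, $\int\hat u_0^2r^{-2}\le C\sum_sn_s^2/s$, where $s=2^{1-j}a$ and $n_s=|\hat\sigma|(\{s/2<r\le s\})$.

For $\rho_\nu$ these masses are at most $Cb^{-9/2}s^{3/2}$, and the sum is $O(b^{-5})$. For the electrons the sum is at most $C\sum_{i\ne j}|x_i-x_j|^{-1}+C\sum_j|x_j-x_0|^{-1}$, taken over electrons in $\{r\le2a\}$. Its mean is bounded by (\ref{pairs}) and (\ref{hardy}).

(b) We claim that $\Xi\le(2+F)^C$ on $B'$. Let $G^2=1+\hat\rho(\chi)$. Then $|\nabla G|^2\le Cb^{-2}$. Since $\Psi$ is an eigenstate, $G\Psi/\|G\Psi\|$ has excess at most $\delta+Cb^{-2}$, and (\ref{screen}) applies to it. The Cauchy and Hardy inequalities give
\[
\langle\uin(x)^2\rangle\le Cb^{-8}+2\Bigl\langle G^2\sum_j\chi(x_j)|x-x_j|^{-2}\Bigr\rangle\le Cb^{-10}.
\]

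Next, $W+\hat u$ is subharmonic away from the nuclei, so it does not exceed its mean over a ball of radius $\epsilon_1\ell/4$. By (\ref{screen}), $\|u\|^2_{L^6(B)}\le C(b^{-5}+\langle\K\rangle)$ in every state. Hence $W(x)+\hat u(x)\le CF+\K$ on $2B'$. By (\ref{psi}), $\Delta\rho\ge-CF\rho$ there. The mean value inequality at the scale $F^{-1/2}$ gives $\rho\le CF^{3/2}\int_B\rho\le CF^{3/2}b^{-3}$. The claim follows.

We split the second integral in (\ref{Xi}) at $r=\ell(2+F)^{-C'}$ with a large $C'$, and bound it by $Cb^{-5}\log^2(2+F)$. Finally, $F=(\zeta\ell)^2\ell^{-3}$ and $\ell^{-1}\le C(b/\ell)^2\zeta\ell$. So $\log(2+F)\le C(\cL+\log(b/\ell))$, and we apply the last inequality of (\ref{sizes}).
\end{proof}

\section{Approximate resolvent}

On the sum of the sectors $N\pm1$ consider the self-adjoint operator
\[
\sfL=\varsigma(\K-\delta_N)+U_{x_0}.
\]
Without the last term, $J^*(\sfL-z)^{-1}J$ would be the usual one-particle Green function of $\Psi$. By (\ref{eom}),
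\begin{equation}
\sfL Jf=JHf-Rf-R'f,\qquad R'f=\int_{5B}U_yJ\bigl((\varpi_y-\varpi_y(x_0))f\bigr)\,dy .
\label{LJ}
\end{equation}
By (\ref{QE}), $\pm U_{x_0}\le Cb^{-3}+\theta\K$ with $\theta\le\min(\frac12,Cb^2)$. Together with (\ref{deltas}) this gives
\begin{equation}
\varsigma\sfL\ge-Cb^{-3},\qquad\K\le C(|\sfL|+b^{-5}).
\label{sep}
\end{equation}

Put
\[
k=\max\bigl(W(x_0)_+^{1/2},F^{1/3}\bigr),\qquad\varrho=\epsilon k^2/F,\qquad\omega=F/k,
\]
with a small constant $\epsilon$. Then $B(x_0,\varrho)\subset B'$, $k\le C\zeta$, $\omega\asymp k/\varrho$ and $cb^{-3}\le\omega\le k^2$.

Let $\eta\ge\omega$, $|z|\le C\eta$ and $\Im z\ne0$. The sign $\lesssim$ means an inequality up to a factor $C(\eta/|\Im z|)^C$. Put
\[
d=\eta^{-1}(k^2+\eta)^{1/2}\le C\varrho,\qquad\m=r^{-1}(1+r/d)^{-10}\,\mathbf 1_{\{r\le\varrho\}} .
\]
Let $\updelta_\varepsilon$ be a radial mollifier of radius $\varepsilon$ at $x_0$. All estimates below are uniform for $\varepsilon$ small enough, depending on $\eta$ and $x_0$.

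For $\Im z>0$ let $k_z=(W(x_0)+z)^{1/2}$ with $\Im k_z>0$, and define
\[
f_z=\phi\,e^{i\alpha}\,(g_z*\updelta_\varepsilon),\qquad g_z(x)=\frac{e^{ik_z|x|}}{4\pi|x|},\qquad f_{\bar z}=\overline{f_z}.
\]
Here $\phi$ is a smooth cut-off equal to $1$ for $r\le\varrho/2$ and to $0$ for $r\ge\varrho$, and $\alpha$ is a real phase, chosen as follows.

If $k^2=W(x_0)$ and $\eta\le k^2$, then $kr+\alpha$ is the distance from $x_0$ in the metric $W\,dx^2$. By (\ref{A-smooth}) the square of this distance is smooth at the scale $\varrho$. Therefore
\[
2k\,\partial_r\alpha+|\nabla\alpha|^2=W-W(x_0),\qquad|\nabla^j\alpha|\le C\omega r^{2-j}\quad(j\le2).
\]
In all other cases $\eta\ge k^2$, and we take $\alpha=0$.

\begin{proposition}\label{prop-res}
We have $(H-z)f_z=\updelta_\varepsilon+e_z$ with $|f_z|+\omega^{-1}|e_z|\lesssim\m$. Further,
\[
(\sfL-z)Jf_z=J\updelta_\varepsilon+\mathsf r_z,\qquad\mathsf r_z=Je_z-Rf_z-R'f_z,
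\]
and
\begin{equation}
\eta\,\|(|\sfL|+\eta)^{-1/2}\mathsf r_z\|^2\lesssim\mathcal R(\eta)\coloneqq\omega^2d+\int\Xi\m^2+(b^{-5}+\zeta^2+\eta)\frac{d^3}{b^3}.
\label{res}
\end{equation}
Moreover, $\sum_{j\ge0}\mathcal R(2^j\omega)\le CF\cL^2$.
\end{proposition}

\begin{proof}
(a) Let $\Im z>0$. Since $\Re k_z\le C(k^2+\eta)^{1/2}$, we have $1/d\lesssim\Im k_z$. This gives the bound for $f_z$ and, for $j\le2$,
\begin{equation}
|\nabla^jf_z|\lesssim(r^{-2}+\zeta^2+\eta)^{j/2}\,\m .
\label{df}
\end{equation}

Let $\varepsilon\le r\le\varrho/2$. With the first choice of $\alpha$,
\[
e_z=\bigl(2(k_z-k)\partial_r\alpha+2ir^{-1}\partial_r\alpha-i\Delta\alpha\bigr)f_z,\qquad|k_z-k|\le C/d .
\]
With the second choice $e_z=(W(x_0)-W)f_z$, and $|W-W(x_0)|\le CFr\le C\omega r/d$ by (\ref{A-grad}). In both cases $|e_z|\le C\omega(1+r/d)|f_z|$.

For $r\ge\varrho/2$ the derivatives of $\phi$ add at most $C\varrho^{-2}(k+|k_z|)e^{-r\Im k_z}\lesssim\omega\m$. For $r\le\varepsilon$ all terms, including $(e^{i\alpha}-1)\updelta_\varepsilon$, are $O(\omega/\varepsilon)$.

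(b) The formula for $\mathsf r_z$ is (\ref{LJ}). The first two terms of $\mathcal R$ bound $\|e_z\|^2$ and, by (\ref{R}), $\|Rf_z\|^2$.

Put $E=a^{-5/2}+\zeta^2+\eta$ and $g=b^3(\varpi_y-\varpi_y(x_0))f_z$. Split $g$ smoothly into pieces $g_s$ supported in the dyadic zones $r\asymp s$. Let $\beta_s=b^{-1}s^{3/2}(1+s/d)^{-10}$. By (\ref{df}) and (\ref{Xi}),
\[
\|g_s\|\lesssim\beta_s,\qquad\|\Delta g_s\|+\|Wg_s\|\lesssim(E+s^{-2})\beta_s,\qquad\|\Xi^{1/2}g_s\|\lesssim b^{-3}s^{-1/2}\beta_s .
\]
Here $b^{-3}s^{-1/2}\le C(E+s^{-2})$. We apply (\ref{KJ}) to each piece and sum the norms. Since $d^{-2}\le\eta$, we get $\|g\|^2+E^{-1}\|\K^{1/2}Jg\|^2\lesssim d^3b^{-2}$.

By (\ref{sep}), $\cQ_E\le C(E/b)^{1/2}\eta^{-1}(|\sfL|+\eta)$. So (\ref{QE}) gives
\[
\eta\,\|(|\sfL|+\eta)^{-1/2}U_yJg\|^2\le C(E/b)^{1/2}\cQ_E[Jg]\lesssim Ed^3b^{-3}.
\]
This proves (\ref{res}).

(c) As $\eta$ runs through $2^j\omega$, both $d$ and $\eta d^3$ decrease geometrically. So the first and the third terms of $\mathcal R$ add up to at most $C\omega^2\varrho+C(b^{-5}+\zeta^2)\le CF$. For the second term we use $\sum_j\m^2\le Cr^{-2}\log(\ell/r)$ and (\ref{Xi}).
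\end{proof}

\section{Tauberian argument}

\begin{proof}[Proof of Theorem~\ref{thm-rho}]
Let $\Pi$ project onto the sector $N-1$. Then $\Pi J\updelta_\varepsilon\to\psi(x_0)$ as $\varepsilon\to0$, and $\rho(x_0)$ is the sum of $\|\psi(x_0)\|^2$ over spins. By (\ref{sep}),
\[
\Sigma_-(\sfL)\le\Pi\le\Sigma_+(\sfL)
\]
for two decreasing functions $\Sigma_\pm$, smooth at the scale $\omega$, equal to $1$ on $(-\infty,-C\omega]$ and to $0$ on $[C\omega,\infty)$.

We write either of them as $\sum_{j\ge0}\Sigma_j$, where $\Sigma_j\ge0$ is smooth at the scale $\eta=2^j\omega$ and supported in $[-C\eta,C\eta]$. For $j\ge1$ we can take the support in $(-\infty,-C'\eta]$, with $C'\ge2$ so large that $\Sigma_j(\sfL)=\Pi\Sigma_j(\sfL)$. Since $\Pi J\updelta_\varepsilon$ converges in norm, we may let $\varepsilon\to0$ in each term separately.

We use the Helffer-Sj\"ostrand formula (\cite{DS}, Chapter~8)
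\[
\Sigma_j(\sfL)=\frac1\pi\int\bar\partial\tilde\Sigma_j(z)\,(\sfL-z)^{-1}\,d\Re z\,d\Im z .
\]
Here $\tilde\Sigma_j$ is an almost analytic extension, supported where $\Re z\in\operatorname{supp}\Sigma_j$ and $|z|\le C\eta$, with $|\bar\partial\tilde\Sigma_j|\le C_n\eta^{-1}(|\Im z|/\eta)^n$ for all $n$. By Proposition~\ref{prop-res},
\begin{equation}
\bigl(J\updelta_\varepsilon,(\sfL-z)^{-1}J\updelta_\varepsilon\bigr)=(\updelta_\varepsilon,f_z)-(Jf_{\bar z},\mathsf r_z)+\bigl(\mathsf r_{\bar z},(\sfL-z)^{-1}\mathsf r_z\bigr).
\label{three}
\end{equation}

(a) The first term equals $(\updelta_\varepsilon,(-\Delta-W(x_0)-z)^{-1}\updelta_\varepsilon)+O(\omega\varepsilon)$. In the limit, after summation in $j$, it contributes
\[
\frac1{6\pi^2}\int\Sigma_\pm(\lambda)\,d_\lambda\bigl(W(x_0)+\lambda\bigr)_+^{3/2}=q^{-1}\rho_\nu(x_0)+O(F).
\]

(b) We have $|\sfL-z|^{-1}\lesssim(|\sfL|+\eta)^{-1}$. So the third term contributes $O(\mathcal R(\eta))$ for each $j$, and $O(F\cL^2)$ in total.

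(c) Consider the second term. If $j\ge1$ and $\eta>k^2$, then $\alpha=0$ and this term is holomorphic near the support of $\tilde\Sigma_j$. It contributes nothing.

There remain $O(\cL)$ values of $j$, with $\eta\le k^2$. For them $\eta\|\m\|^2\le Ck$. By (\ref{first}),
\[
|(Jf_{\bar z},\mathsf r_z)|\lesssim\int\m^2\bigl(\omega+|u|+|\langle U_{x_0}\rangle|\bigr)+b^{-3}\|\m\|^2+b^6\int\m^2\rho ,
\]
where we split the integral over $p$ at $|p|=b^{-3}$ and used (\ref{planch}). We have $|\langle U_{x_0}\rangle|\le Cb^{-3}\le C\omega$, and $\m$ is radial and decreasing. So, by (\ref{hardy}), each such $j$ contributes at most
\[
C\bigl(k\omega+k\,\cM u(x_0)+k^2b^{-1}\bigr)\le C\bigl(F+\zeta\,\cM u(x_0)\bigr),
\]
where the maximal function is now taken over the balls $B(x_0,r)\subset B'$.

(d) We have proved that
\begin{equation}
|\sigma(x_0)|\le CF\cL^2+C\zeta\cL\,\cM u(x_0).
\label{pass}
\end{equation}
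By (\ref{screen}) and Sobolev's inequality, the quadratic mean of $u$ over $4B'$ is at most $C\ell^{-1/2}b^{-5/2}\le C\zeta/\ell$. We apply (\ref{pass}) at all points of $B'$. By the maximal theorem, the quadratic mean of $\sigma$ over $B'$ is at most $CF\cL^2$. The interior estimate for $\Delta u=4\pi\sigma$ gives
\[
|u(x_0)|\le C(\zeta\ell^{-1}+\ell^2F\cL^2)\le C\zeta\ell^{-1}\cL^2 .
\]
This holds throughout our range. Inserting it into (\ref{pass}), we get $|\sigma(x_0)|\le CF\cL^3$.

Finally, $|W_\nu-W_{\nu_N}|\le\nu_*$ by (\ref{A-teller}). So replacing $\rho_\nu$ by $\rho^\TF$ changes the potential by $O(1)$ and the density by $O(\zeta)$. This proves (\ref{main-rho}) and (\ref{main-u}).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Statement (i) follows from Theorem~\ref{thm-I} and $\nu_{N+1}\le\nu_N$.

For (ii) we sum Theorem~\ref{thm-I} over $Z-n<N\le Z$. Since $\partial_N\mathcal E^\TF_N=-\nu_N$ and $\nu_N$ is monotone, $\sum\nu_N$ differs from $\mathcal E^\TF_{Z-n}-\mathcal E^\TF_Z$ by at most $\nu_{Z-n}\le Cn^{4/3}$.

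In (iii), $\rho^\TF\to\frac3\pi c_{\mathsf S}|x|^{-6}$ as $Z\to\infty$, with $c_{\mathsf S}=(18\pi/q)^2$. This gives the first estimate. Next, let $\phi$ be a cut-off equal to $1$ for $|x|\le R$ and to $0$ for $|x|\ge2R$, with $R$ small. We estimate $\int\phi(\rho_\Psi-\rho^\TF)$ by moving the Laplacian onto $\phi$ and using (\ref{main-u}), and the contribution of $R\le|x|\le2R$ by (\ref{main-rho}). Both densities have mass $Z$, so
\[
\limsup_{Z\to\infty}\Bigl|\int_{|x|>R}\rho_\Psi-4c_{\mathsf S}R^{-3}\Bigr|\le CR^{-2}|\log R|^3 .
\]
The integral is monotone in $R$, and the estimate for $R_n$ follows.
\end{proof}

\begin{appendices}
\chapter{Properties of the Thomas-Fermi potential}
\label{sect-A}

\section{Comparison}

Let $\Phi_z(x)=z^{4/3}\Phi_1(z^{1/3}x)$ be the potential of the neutral Thomas-Fermi atom of charge $z$. By \cite{LS,L2} it is radial and decreasing, $\Phi_z\asymp\min(z|x|^{-1},|x|^{-4})$, and $|x|^4\Phi_1\to c_{\mathsf S}$ at infinity, where $4\pi\varkappa c_{\mathsf S}^{1/2}=12$. We fix $A$ such that
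\begin{equation}
\Phi_z(x)\ge0.99\,c_{\mathsf S}|x|^{-4}\qquad\text{for }|x|\ge Az^{-1/3}.
\label{A-somm}
\end{equation}

\begin{proposition}\label{prop-TF}
\begin{enumerate}
\item For $\nu,\nu'\ge0$
\begin{equation}
\max_m\Phi_{Z_m}(x-\y_m)-\nu\le W_\nu\le\sum_m\Phi_{Z_m}(x-\y_m),\qquad|W_\nu-W_{\nu'}|\le|\nu-\nu'| .
\label{A-teller}
\end{equation}
\item $W_\nu+\nu\le C\nu^{3/4}/\ell$ for $\ell\ge C\bar r$, and $Z-\int\rho_\nu\le C\nu^{3/4}$.
\item Under \textup{(\ref{hyp})}, $\nu_N\le C_3Z^{4/3}$. If $0<\nu\le C_3Z^{4/3}$, then $Z-\int\rho_\nu\ge c\nu^{3/4}$. If also $\epsilon_1$ is small enough, there is a near cell with $b\asymp\ell\asymp\bar r$ and $\nu\le W_\nu\le C\nu$ on $10B$.
\end{enumerate}
\end{proposition}

\begin{proof}
The potential solves $\Delta W=4\pi\varkappa W_+^{3/2}-4\pi\sum Z_m\updelta_{\y_m}$ and tends to $-\nu$ at infinity. Statement (i) is the comparison principle for this equation.

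For (ii) let $3c_{\mathsf S}R^{-4}=\nu$. Put $f=c_{\mathsf S}|x|^{-4}+\nu$ for $|x|\le R$, and $f=4c_{\mathsf S}R^{-3}/|x|$ for $|x|\ge R$. Away from $0$ this function is $C^1$, and $\Delta f\le4\pi\varkappa(f-\nu)_+^{3/2}$. So $\sum_mf(x-\y_m)-\nu$ is a supersolution and majorizes $W_\nu$. The charge is read off at infinity.

For (iii), $W_\nu\le V-\nu$ gives $\int\rho_\nu\le CZ^3\nu^{-3/2}$, which bounds $\nu_N$. If $\nu\le C_3Z^{4/3}$, then by (i) $W_\nu\ge\nu$ on a ball of radius $c\bar r$ around the heaviest nucleus. The function $\min(W_\nu,0)+\nu$ is superharmonic and equals $\nu$ on this ball; this bounds the charge from below. The ball contains a smaller one, of radius $c'\bar r$, at distance at least $c'\bar r$ from all the nuclei. We put the cell at its centre.
\end{proof}

Suppose that $|W|\le C\beta^2$ on $B(x,\ell/2)$, where $\ell=\ell(x)$ and $\beta\ell^2\le C$. Then $|\Delta W|\le C\beta^2\ell^{-2}$ there, and
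\begin{equation}
|\nabla W|\le CF\quad\text{on }B(x,\ell/4),\qquad F=\beta^2/\ell .
\label{A-grad}
\end{equation}
Let $k^2=|W(x)|>0$ and $\varrho=\epsilon k^2/F$ with a small $\epsilon$. Then $|W|\asymp k^2$ on $B(x,2\varrho)$, so the nonlinearity is smooth there. Since $k\varrho^2\le C$, elliptic regularity gives
\begin{equation}
|\partial^\alpha W|\le C_\alpha k^2\varrho^{-|\alpha|}\qquad\text{on }B(x,\varrho).
\label{A-smooth}
\end{equation}
In Section~\ref{sect-5} we use this with $\beta=\zeta$.

\section{Spectral function}

We need the local pointwise Weyl law (\cite{Iv1}, Chapters~4 and~5). Let $-h^2\Delta-w$ be self-adjoint and semibounded in $L^2(\bR^3)$, with $h\le C$. Let $|\partial^\alpha w|\le C_\alpha$ and $|w|\ge c$ in $B(0,1)$. Then the kernel of the projector onto its non-positive spectrum satisfies
\begin{equation}
\Bigl|\uptheta(h^2\Delta+w)(0,0)-\frac{w(0)_+^{3/2}}{6\pi^2h^3}\Bigr|\le Ch^{-2},
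\label{A-weyl}
\end{equation}
and the constant does not depend on $w$ outside $B(0,1)$.

\begin{proposition}\label{prop-Weyl}
For a near cell and a level $\lambda$, we have $|e|\le Cb^{-3}\ell^{-2}$ at the points of $4B$ with $\ell\ge b^2$. Estimate \textup{(\ref{weyl})} holds for all cells.
\end{proposition}

\begin{proof}
For far cells $e=\rho_P=0$ on $4B$. Consider a near cell.

By the IMS formula, $\Tr[(H-\lambda)\phi P\phi]\le\int|\nabla\phi|^2\rho_P$ for a cut-off $\phi$. Let $X(r)=\int_{B(x,r)}\rho_P^{5/3}$. The Lieb-Thirring and Young inequalities give, for $r<r'$,
\[
X(r)\le\tfrac12X(r')+C\int_{B(x,r')}\bigl((W+\lambda)_++(r'-r)^{-2}\bigr)^{5/2}.
\]
Iterating over radii between $r$ and $2r$, we get
\begin{equation}
X(r)\le C\int_{B(x,2r)}\bigl((W+\lambda)_++r^{-2}\bigr)^{5/2}.
\label{A-LT}
\end{equation}

Let $x\in4B$ and $\ell\ge b^2$. We use (\ref{A-grad}) with $\beta^2=b^{-3}/\ell$, so that $F=b^{-3}\ell^{-2}$. If $|W(x)|\ge F^{2/3}$, we rescale the ball in (\ref{A-smooth}) and apply (\ref{A-weyl}) with $h=1/(k\varrho)$. This gives $|e(x)|\le Ck^2/\varrho\le CF$.

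Otherwise $|W|+|\lambda|\le CF^{2/3}$ on a ball of radius $\asymp F^{-1/3}$ around $x$. Then (\ref{A-LT}) and the inequality $\Delta\rho_P\ge-2(W+\lambda)\rho_P$ give $\rho_P(x)\le CF$, and again $|e(x)|\le CF$.

Now $\|b^{-3}\ell^{-2}\|_{L^{6/5}(4B)}\le Cb^{-5/2}$. On a ball $B(\y_m,b^2)$ meeting $4B$, estimates (\ref{A-LT}) and (\ref{Wb}) give $\int|e|^{5/3}\le Cb^{-13/2}$. By H\"older's inequality the $L^{6/5}$-norm of $e$ there is also at most $Cb^{-5/2}$. It follows that $\int_{4B}\rho_P\le Cb^{-3}$, and (\ref{weyl}) is proved.
\end{proof}
\end{appendices}

\end{document}
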